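# The projective Lichnerowicz conjecture in arbitrary signature

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a connected Lie group of projective transformations of a closed or geodesically complete pseudo-Riemannian manifold acts affinely, unless a constant multiple of the metric is Riemannian of constant positive curvature. For closed n-manifolds of indefinite signature we prove more: the affine group has index at most 2n in the full projective group. This bound is attained for every odd n ≥ 3.

## 1. Introduction

Throughout, $(M,g)$ is a smooth connected pseudo-Riemannian manifold of dimension $n\ge2$. *Complete* means geodesically complete; in indefinite signature, closed manifolds need not be complete. The group $\mathrm{Proj}(M,g)$ consists of the diffeomorphisms preserving unparametrized geodesics. Its subgroup $\mathrm{Aff}(M,g)$ consists of those preserving the Levi-Civita connection.

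Gregorovič and Zalabová [GZ] ask which curved parabolic geometries have automorphisms with a natural action at a fixed point, and when these are generalized geodesic symmetries. They treat homogeneous geometries. Behind their question, and the study of higher order fixed points in [CM], lies the Lichnerowicz problem: which geometries have automorphisms that do not come from a more rigid underlying structure?

The expected rigidity fails for conformal structures of higher signature [F] and for many other parabolic geometries [E]. For projective structures of metrics, the expected answer is the following conjecture, attributed to Lichnerowicz and Obata (see [KM, §1.2] and [MM, §5]).

**Conjecture.** *Let a connected Lie group act projectively on a closed or complete $(M,g)$. Then it acts affinely, or a constant multiple of $g$ is Riemannian of constant curvature $1$.*

The best previous results are these.

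- Matveev [M1] proved the conjecture for Riemannian metrics.
- For degree of mobility at least three, it was proved by Kiosak and Matveev [KM] (complete, $n\ge3$) and by Matveev and Mounoud [MM] (closed).
- It was proved for closed surfaces by Matveev [M2], and for closed Lorentzian manifolds by Bolsinov, Matveev and Rosemann [BMR].
- Zeghib [Z] proved that $\mathrm{Aff}$ has finite index in $\mathrm{Proj}$ for closed Riemannian manifolds not covered by a round sphere, and conjectured this in every signature. Matveev [M3] bounded the index by $2$ for complete Riemannian metrics of nonconstant curvature.

To my knowledge, the conjecture was open for closed manifolds of signature $(p,q)$ with $p,q\ge2$, and for complete manifolds of every indefinite signature. We settle all these cases, and Zeghib's conjecture for closed manifolds.

**Theorem A.** *If $(M,g)$ is closed and indefinite, then $[\mathrm{Proj}(M,g):\mathrm{Aff}(M,g)]\le 2n$. Equality occurs for every odd $n\ge3$.*

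**Theorem B.** *If $(M,g)$ is complete and indefinite, every complete projective vector field is affine.*

The group $\mathbb R$ has no proper subgroup of finite index. So these theorems and [M1] give:

**Corollary C.** *The projective Lichnerowicz conjecture holds in every dimension $n\ge2$ and every signature.*

Theorem A also answers the question of [GZ] for these projective structures, without homogeneity.

**Corollary D.** *If $(M,g)$ is closed and indefinite, $\mathrm{Proj}(M,g)$ preserves a volume density and a connection in the projective class. A projective transformation whose differential at a fixed point is scalar is either the identity or the geodesic symmetry of this connection at that point.*

*Proof.* Affine maps rescale $\mathrm{vol}_g$ by a constant, which is $1$ by compactness. So the $\mathrm{Proj}$-orbit of $\mathrm{vol}_g$ is finite, and its geometric mean is invariant. Exactly one torsion-free connection in the projective class makes this density parallel. The scalar is $\pm1$ because volume is preserved, and an affine map is determined by its $1$-jet. ∎

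The main obstacle in indefinite signature is that the tensor relating two metrics with the same geodesics can have large Jordan blocks with nonconstant eigenvalues. Section 3 shows that this never happens on a closed manifold. Section 4 derives an explicit system of ODEs for the eigenvalues along geodesics, and shows that its singularities contradict completeness. Section 5 treats an extra case in dimension two. We do not address finiteness of the index for noncompact manifolds.

## 2. Preliminaries

### 2.1. Known facts

Write $(X\odot Y)Z=g(X,Z)Y+g(Y,Z)X$. Let $\mathcal S$ be the space of self-adjoint $(1,1)$-tensors satisfying Sinjukov's equation
$$\nabla_XL=X\odot\Lambda,\qquad \Lambda=\operatorname{grad}\lambda,\quad \lambda=\tfrac12\operatorname{tr}L. \tag{1}$$
Its dimension is the *degree of mobility*. The following facts are standard [KM, §2.1], [EM].

- $\mathcal S$ is finite-dimensional, and a solution is determined by its restriction to any nonempty open set.
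- The metrics with the same geodesics as $g$ are the metrics $g_A=|\det A|^{-1}g(A^{-1}\cdot,\cdot)$, with $A\in\mathcal S$ everywhere invertible.
- The connections of $g$ and $g_A$ agree exactly when $\operatorname{tr}A$ is constant. If $s$ is an affine parameter for $g$, then $\int ds/|\det A|$ is one for $g_A$.
- If $\phi^*g=g_A$, then $T_\phi C=(\phi^*C)A$ is a linear automorphism of $\mathcal S$. This defines a right action of $\mathrm{Proj}(M,g)$.

We also use five published results.

**(Q1)** [MM, Cor. 5.2] If $M$ is closed, $g$ is indefinite, and some $g_A$ has a different connection from $g$, then $\dim\mathcal S=2$.

**(Q2)** [KM, Thm. 1] If $n\ge3$, $g$ is indefinite and complete, and some complete $g_A$ has a different connection, then $\dim\mathcal S=2$.

**(Q3)** [BKM, Thm. 6.1], see also [BM]. On a closed manifold, a nonreal eigenvalue of a Nijenhuis operator at one point is an eigenvalue of the same multiplicity at every point. Solutions of (1) are Nijenhuis operators.

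**(Q4)** Bronshtein's theorem [PR, Thms. 2.1, 2.2]. If $z^m+\sum a_jz^{m-j}$ has smooth coefficients and only real roots, its ordered roots are locally Lipschitz. For one parameter, their Lipschitz constants on $[-1,1]$ are at most $C_m\max_j\|a_j\|_{C^m[-2,2]}^{1/j}$.

**(Q5)** Fatou's theorem [HW]. A positive harmonic function on a planar Lipschitz domain has finite nontangential limits at almost every boundary point, with respect to arc length.

For $L\in\mathcal S$ put
$$\chi(z)=\det(z-L),\qquad R=(z-L)^{-1},\qquad S(z)=\chi(z)R.$$
The tensor $S$ is polynomial in $z$. Equation (1) gives
$$\nabla_XR=RX\odot R\Lambda,\qquad \operatorname{grad}\chi(z)=-2S(z)\Lambda. \tag{2}$$
Hence the polynomial $I_\xi(z)=g(S(z)\xi,\xi)$ is constant along a geodesic with velocity $\xi$. These are the integrals of Painlevé and Matveev–Topalov.

A *cluster* is a group of eigenvalues separated from the others. Its spectral subspace $E$ and projector $\Pi$ are smooth. For a polynomial $h$, equation (1) gives
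$$\operatorname{grad}\operatorname{tr}\big(h(L)|_E\big)=2h'(L)\Pi\Lambda. \tag{3}$$
Multiplicity always means algebraic multiplicity. We extend $g$ complex-bilinearly when needed.

### 2.2. Three lemmas

Parts (a) and (b) of the first lemma are essentially known, compare [BM].

**Lemma 1.** *Let $\rho$ be an eigenvalue of constant multiplicity $k$ on an open set, with $d\rho\ne0$. Put $V=\operatorname{grad}\rho$ and $N=L-\rho$.*

*(a) $NV=0$, $\Pi\Lambda=\frac k2V$, and $N\nabla_YV=Y(\rho)(V-\Lambda)-g(\Lambda,V)Y$.*

*(b) $g(S(\rho)\cdot,\cdot)=f\,d\rho\otimes d\rho$, where $f$ is smooth and nonzero on a dense subset.*

*(c) If $k\ge2$, then $g(V,V)=0$, and for $W=NX$,*
$$\nabla_WV=X(\rho-\lambda)V,\qquad W(f)=2f\,X(\operatorname{tr}L-\rho). \tag{4}$$

*Proof.* (a) Apply (3) with $h=z$ and $h=z^2$. Then differentiate $NV=0$.

(b) Where $S(\rho)\neq0$, it is self-adjoint of rank one with image spanned by $V$. This gives $f$. Suppose $f$ vanishes on an open set. Take there a non-null $\xi$ with $\xi(\rho)\ne0$. Along its geodesic $I_\xi(\rho(s))=0$, so $I_\xi\equiv0$. But the leading coefficient of $I_\xi$ is $g(\xi,\xi)\neq0$.

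(c) By (2), $S(\rho)\Lambda=0$. By (b), $g(\Lambda,V)=0$, so $g(V,V)=0$. Now
$$g(\nabla_WV,Y)=g(N\nabla_YV,X)=Y(\rho)X(\rho-\lambda),$$
which is the first identity. Since $RW=(z-\rho)RX-X$, (2) gives
$$\nabla_WS=(z-\rho)\nabla_XS-X\odot S\Lambda+2X(\lambda)S.$$
As $W(\rho)=0$, it follows that $\nabla_W(S(\rho))=2X(\lambda)S(\rho)$. Combining this with (b) and the first identity gives the second. ∎

Suppose all eigenvalues of $L$ on $M$ lie in $[0,1]$. Call a point *elementary* if, near it, the spectrum consists of one simple eigenvalue $\rho\in(0,1)$ with $d\rho\neq0$, and otherwise only of the constants $0$ and $1$. There we have an orthogonal decomposition $TM=E_0\oplus\mathbb RV\oplus E_1$ into generalized eigenspaces. Put
$$u=\frac{g(V,V)}{\rho(1-\rho)}\ne0. \tag{5}$$
The next lemma adapts a Hessian argument from [MM].

**Lemma 2.** *Let $x_j\to y$ be elementary points at which $u$ has the same value. If $\rho(x_j)\to i\in\{0,1\}$, then $ug$ is positive definite on $E_i(x_j)$ for large $j$.*

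*Proof.* Replacing $L$ by $1-L$ if necessary, assume $i=1$. Near $x_j$ we have $\Lambda=V/2$. By Lemma 1(a), the self-adjoint operator $\nabla V$ preserves $\mathbb RV$ and equals $\frac12g(V,V)(\rho-L)^{-1}$ on $V^\perp$. Its only eigenvalue on $E_1$ is therefore $-u\rho/2$.

Let $\mu$ be the sum of the eigenvalues close to $1$. It is smooth near $y$ and has a maximum at $y$. Near $x_j$, for large $j$, it equals $\rho$ plus a constant. Put $H=\nabla\operatorname{grad}\mu$, and let $F$ be the generalized eigenspace of $H_y$ for $-u/2$.

On $F$ the form $g(H_y\cdot,\cdot)$ is nondegenerate and nonpositive, hence negative definite. Since $H_y$ is self-adjoint for this form, $H_y|_F=-u/2$. So $ug>0$ on $F$. The corresponding spectral subspaces of $H_{x_j}$ converge to $F$ and contain $E_1(x_j)$. ∎

**Lemma 3.** *Let $g$ be complete, and let $X$ be a null eigenvector of $L\in\mathcal S$ at some point.*

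*(a) If $X$ is real, the velocity of its geodesic remains an eigenvector. Its eigenvalue is $\lambda$ plus a constant, and $\lambda$ is an affine function of the parameter. So if $X(\lambda)\ne0$, every real number is an eigenvalue somewhere.*

*(b) If the eigenvalue is nonreal and $X(\lambda)\ne0$, then $L$ has arbitrarily large real eigenvalues.*

*Proof.* Put $H=\nabla\Lambda$. Differentiating (1) gives
$$[\mathrm{Rm}(Y,Z),L]=Z\odot HY-Y\odot HZ.$$
Evaluate the associated quadratic forms on an eigenvector $X$ of $L$. The left side vanishes, so $X\wedge HX=0$. Thus every eigenvector of $L$ is an eigenvector of $H$.

(a) We have $\nabla_{\dot\gamma}(L\dot\gamma)=\dot\lambda\dot\gamma$, so $\dot\gamma$ remains an eigenvector. Then $\ddot\lambda=g(H\dot\gamma,\dot\gamma)=0$.

(b) Let $\rho$ be the eigenvalue, and scale $X$ so that $X(\lambda)=1/(\rho-\bar\rho)$. The plane $K$ spanned by $\operatorname{Re}X$ and $\operatorname{Im}X$ is totally null. Transport it in parallel along the geodesic with velocity $\xi=X+\bar X$. By (1) it stays $L$-invariant, and in a parallel frame
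$$L|_K=L_0+\xi\otimes\theta(s),\qquad \theta(0)=0,\quad\dot\theta=d\lambda|_K.$$
The characteristic polynomial $q_s(z)$ of $L|_K$ is affine in $\theta$, and our scaling gives $\dot q_0=-1$.

Whenever $q_s$ has distinct roots, $H\xi\in K$, so $\ddot\theta=0$. The discriminant of $q_0-s$ has a single zero, which is simple. By continuation across it, $q_s=q_0-s$ for all $s$. Now let $s\to+\infty$. ∎

## 3. Closed manifolds

Let $M$ be closed and $L\in\mathcal S$. By (Q3), the real eigenvalues $\rho_1\le\dots\le\rho_r$ are the roots of a polynomial with smooth coefficients. By (Q4) they are Lipschitz. We first prove a Sard-type lemma that remains valid where eigenvalues collide.

**Lemma 4.** *For almost every $t\in\mathbb R$ the following holds. If $t$ is an eigenvalue of multiplicity $m$ at $x$, there is a smooth vector field $X$ near $x$ such that:*

- *$X(\operatorname{tr}L)(x)=m$;*
- *if $\rho_i(x)=t$, then $X(\rho_i)(y)\to1$ as $y\to x$ through points where $\rho_i$ is differentiable.*

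*Proof.* Let $J$ be an interval of indices. On the open set where $\{\rho_j\}_{j\in J}$ is a cluster, its mean $\mu$ and the function $q=\sum_{j\in J}(\rho_j-\mu)^2$ are smooth.

Fix a countable atlas. For each chart and each set $\mathcal A$ of coordinate indices, consider the submanifold where the functions $\partial_aq$, $a\in\mathcal A$, vanish and have independent differentials. By Sard's theorem, almost every $t$ is a regular value of the restriction of $\mu$ to each of these countably many submanifolds. Fix such a $t$.

Take $J=\{j:\rho_j(x)=t\}$. Then $q$ has its minimum value $0$ at $x$. Choose $\mathcal A$ to index a basis of the rows of $\operatorname{Hess}_xq$. The corresponding submanifold has tangent space $\ker\operatorname{Hess}_xq$ at $x$. So there is $X\in\ker\operatorname{Hess}_xq$ with $X(\mu)=1$.

By (3), $\operatorname{grad}\mu$ and $\operatorname{grad}q$ are sections of the cluster's subbundle $E$, and the latter vanishes at $x$. So $E_x^\perp$ lies in the kernels of both $d\mu$ and $\operatorname{Hess}_xq$. We may therefore take $X\in E_x$, and then (3) gives $X(\operatorname{tr}L)=m$.

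Choose coordinates with $x=0$ and $X=\partial_1$. Write
$$\prod_{j\in J}\big(z-(\rho_j-\mu)\big)=z^m+\sum a_jz^{m-j}.$$
We have $q(se_1)=o(s^2)$ and $|a_j|\le Cq^{j/2}$. So the smooth function $a_j(se_1)$ is $O(|s|^{j+1})$.

It follows that the functions $s\mapsto\delta^{-j}a_j(y+\delta se_1)$ have arbitrarily small $C^m[-2,2]$ norm, if we choose first $\delta$ and then $|y|$ small. They are the coefficients of the polynomial with roots $\delta^{-1}(\rho_j-\mu)(y+\delta se_1)$. By (Q4), $\partial_1(\rho_j-\mu)(y)\to0$ as $y\to0$. ∎

**Theorem 5.** *On a closed manifold, an eigenvalue of $L\in\mathcal S$ that has constant multiplicity $k\ge2$ on an open set is locally constant there.*

*Proof.* Suppose not. By (Q3) we may take the eigenvalue to be some $\rho=\rho_i$. Let $U\neq\emptyset$ be the set of all points near which $\rho_i$ has multiplicity $k$ and $d\rho_i\ne0$. By Lemma 1(b), we can choose $x_0\in U$ with $f(x_0)\ne0$ and with $t=\rho(x_0)$ as in Lemma 4.

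On the compact closure of $U_t=U\cap\{\rho=t\}$, the multiplicity of $t$ is at least $2$. Lemma 4 and a partition of unity give a smooth vector field $X$ on $M$ with
$$X(\rho)\ge\tfrac12,\qquad X(\operatorname{tr}L-\rho)\ge\tfrac12\qquad\text{on }U_t. \tag{6}$$
The field $W=(L-\rho)X$ is Lipschitz on $M$. It has a global flow $\psi_s$ of bi-Lipschitz homeomorphisms.

We claim that $\psi_s$ preserves $U_t$. At a point where all the $\rho_j$ are differentiable, equal eigenvalues have equal differentials, because they are ordered. There (3) gives $d\rho_j\circ L=\rho_j\,d\rho_j$. Hence, almost everywhere,
$$W(\rho)=0,\qquad |W(\rho_j-\rho)|\le C|\rho_j-\rho|.$$
The flow preserves null sets. By Fubini's theorem, Gronwall's inequality and continuity, it preserves $\rho$ and each set $\{\rho_j=\rho\}$.

So the flow preserves the interior of the set where $\rho$ has multiplicity $k$. On that interior $W$ is smooth, so the condition $d\rho\ne0$ is preserved too. This proves the claim.

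By (4) and (6), $|f(\psi_sx_0)|\ge e^s|f(x_0)|$ for $s\ge0$. But $f=g(S(t)X,X)/X(\rho)^2$ is bounded on $U_t$, a contradiction. ∎

### Proof of the bound in Theorem A

Assume $\mathrm{Proj}\ne\mathrm{Aff}$. By (Q1), $\mathcal S=\langle\mathrm{Id},L\rangle$ with $\operatorname{tr}L$ nonconstant. Following Zeghib [Z], we let the group act on the spectrum.

If $T_\phi L=aL+b$ and $T_\phi\mathrm{Id}=cL+d$, then $\phi^*L=m_\phi(L)$, where $m_\phi(z)=(az+b)/(cz+d)$. The kernel of the homomorphism $\phi\mapsto m_\phi$ lies in $\mathrm{Aff}$. So it suffices to show that its image $\Gamma\subset PGL_2(\mathbb R)$ has order at most $2n$.

The group $\Gamma$ preserves $\Sigma=\bigcup_i\rho_i(M)$. This is a union of at most $n$ compact intervals, and it is infinite by (Q3). Normalize $L$ so that $\min\Sigma=0$ and $\max\Sigma=1$. The orientation-preserving subgroup of $\Gamma$ has index at most $2$ and permutes the at most $n$ components of $\mathbb{RP}^1\setminus\Sigma$. We show that its stabilizer of the component containing $\infty$ is trivial.

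Suppose $m_\phi\neq\mathrm{id}$ lies in this stabilizer. It fixes $0$ and $1$. After replacing $\phi$ by $\phi^2$,
$$T_\phi L=\alpha L,\qquad T_\phi(1-L)=\beta(1-L),\qquad \alpha,\beta>0,\quad\alpha\ne\beta.$$
The finite set of nonreal eigenvalues is invariant under the hyperbolic map $m_\phi$, so it is empty. For $j\in\mathbb Z$,
$$(\phi^j)^*g=g_{A_j},\qquad(\phi^j)^*L=\alpha^jLA_j^{-1},\qquad A_j=\alpha^jL+\beta^j(1-L). \tag{7}$$

Choose a point $x$ with $d\lambda\neq0$ near which all multiplicities are constant, including the multiplicities $m_0,m_1\ge0$ of $0$ and $1$. Some eigenvalue $\rho=\rho_i$ has $d\rho\ne0$ at $x$, so $0<\rho(x)<1$. By Theorem 5 it is simple, so $g(V,V)\ne0$. Define $u$ by (5).

Since $\phi$ preserves $d\log\frac{\rho}{1-\rho}$, formula (7) gives
$$u(\phi^jx)=u(x)\,\big(\alpha^{m_1+1}\beta^{m_0+1}\big)^j\prod_{\rho'}\big(\alpha^j\rho'+\beta^j(1-\rho')\big). \tag{8}$$
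Here $\rho'$ runs, with multiplicity, over the other eigenvalues of $L_x$ in $(0,1)$.

Apply (Q4) to $\chi(z^2)$ and $\pm\chi(1-z^2)$. It shows that $\sqrt\rho$ and $\sqrt{1-\rho}$ are Lipschitz, so the left side of (8) is bounded. The right side is $u(x)$ times a positive combination of distinct exponentials in $j$. It is bounded on $\mathbb Z$ only if the product is empty and $\alpha^{m_1+1}\beta^{m_0+1}=1$.

Thus all the points $\phi^jx$ are elementary, with the same value of $u$. At the two ends of the orbit, $\rho$ tends to $0$ and to $1$. By compactness and Lemma 2, $ug>0$ on $E_0$ at some point of the orbit, and on $E_1$ at some point of the orbit.

The operators $(1-\tau)+\tau A_j$, $0\le\tau\le1$, are invertible and self-adjoint, and they preserve $E_0$ and $E_1$. So by (7) the signatures of $E_0$ and $E_1$ are constant along the orbit. Also $ug(V,V)>0$. Hence $ug$ is positive definite at $x$, contradicting indefiniteness. ∎

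### Sharpness

Let $n$ be odd and $0<\varepsilon<\pi/4n$. On the torus with coordinates $x_i\in\mathbb R/2\pi\mathbb Z$, $i\in\mathbb Z/n$, put
$$\theta_i=\frac{i\pi}n+\varepsilon\sin x_i\pmod\pi,\qquad \rho_i=\cot(\theta_i-\delta),$$
$$g^\delta=\sum_i\sin^{n-3}(\theta_i-\delta)\prod_{j\ne i}(\rho_j-\rho_i)\,dx_i^2.$$
Here $\delta$ runs over the $2n$ values $\pm\pi/4n+j\pi/n$ modulo $\pi$. These metrics are indefinite and have Levi-Civita's form, so $L=\operatorname{diag}(\rho_i)$ solves (1) for $g^\delta$.

The coefficient of $dx_i^2$ equals
$$\frac{\prod_{j\ne i}\sin(\theta_i-\theta_j)}{\sin(\theta_i-\delta)\prod_j\sin(\theta_j-\delta)}.$$
Hence $g^{\delta'}=\pm(g^\delta)_A$ with $A=\cos(\delta'-\delta)-\sin(\delta'-\delta)L$. The $2n$ metrics therefore have the same geodesics and pairwise different connections.

The cyclic permutation of coordinates shifts $\delta$ by $\pm\pi/n$, and the map $x_i\mapsto-x_{-i}$ changes its sign. These maps permute the $2n$ metrics transitively, so the index is $2n$. ∎

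## 4. Complete manifolds

Suppose Theorem B fails. Let $v$ be a complete non-affine projective field with flow $\phi_t$. Write $\phi_t^*g=g_{A_t}$; all these metrics are complete. Let $\mathcal S_0$ be the span of the tensors $A_t=T_{\phi_t}\mathrm{Id}$, and put $L=\partial_tA_t|_{t=0}\in\mathcal S_0$. Then
$$\mathcal L_vg=-g\big((L+\operatorname{tr}L)\cdot,\cdot\big). \tag{9}$$
Since $v$ is not affine, $\operatorname{tr}L$ is nonconstant.

If $n\ge3$, then $\dim\mathcal S_0=2$ by (Q2). Section 5 proves the same for $n=2$, independently of this section. Here we show that $\dim\mathcal S_0=2$ is impossible.

The first step goes back to Fubini and Solodovnikov. Differentiating $(\phi_t^*L)A_t\in\mathcal S_0$ gives
$$\mathcal L_vL=P(L),\qquad P(z)=-z^2+p_1z+p_0, \tag{10}$$
with real constants $p_0,p_1$. Along the flow, eigenvalues solve $\dot z=P(z)$ for all time. Therefore:

**(B)** Every real eigenvalue lies in $[r_0,r_1]$, where $r_0\le r_1$ are the real roots of $P$. If $P$ has no real root, there are no real eigenvalues.

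### 4.1. A conservation law

Primes denote $\partial_z$. Away from the roots of $P$, define $\omega(z)\ne0$ locally by
$$\frac{\omega'}{\omega}=\frac{(n+1)(P'+z)}{2P}.$$

**Lemma 6.** *Along a geodesic with velocity $\xi$, put $I=I_\xi$ and $b=g(Rv,\xi)$. Wherever $PI\chi\ne0$,*
$$\partial_s\Big(\frac{\omega b}{P\sqrt I}\Big)=-\partial_z\Big(\frac{\omega\sqrt I}{\chi}\Big). \tag{11}$$

*Proof.* Put $a=g(R\xi,\xi)=I/\chi$, and write $gR=g(R\cdot,\cdot)$. We have
$$\dot b=g((\nabla_\xi R)v,\xi)+g(R\nabla_\xi v,\xi),$$
$$\mathcal L_v(gR)(\xi,\xi)=g((\nabla_vR)\xi,\xi)+2g(R\nabla_\xi v,\xi).$$
By (2), these give
$$2\dot b=\mathcal L_v(gR)(\xi,\xi)-a\,v(\chi)/\chi.$$
Now use (9), (10) and $P(L)=P-P'(z-L)-(z-L)^2$, where $P$ and $P'$ on the right are evaluated at $z$. We get
$$\mathcal L_v(gR)(\xi,\xi)=-Pa'-(P'+z+\operatorname{tr}L)a,$$
$$-v(\chi)/\chi=\operatorname{tr}\big(RP(L)\big)=P\chi'/\chi-n(P'+z)+\operatorname{tr}L.$$
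The traces cancel, leaving
$$2\dot b=-2PI\,(1/\chi)'-\big(PI'+(n+1)(P'+z)I\big)/\chi.$$
This is (11). ∎

### 4.2. Good points

Call an eigenvalue *moving* if it is not a root of $P$. Let $\ell\ge1$ be the maximal number of moving eigenvalues at a point, counted with multiplicity. On the open set where this maximum is attained, $\chi=\chi_0\chi_1$. Here $\chi_1$ has the $\ell$ moving eigenvalues as roots, and $\chi_0$ is locally constant. In §§4.2–4.3, $E$ and $\Pi$ refer to the cluster of all moving eigenvalues.

Put $B(z)=g(S(z)v,v)$. Call a point of this open set *good* if $B(\rho)\ne0$ for every moving eigenvalue $\rho$. This is an open condition.

Where a moving $\rho$ has locally constant multiplicity, $v(\rho)=P(\rho)\ne0$. So Lemma 1 applies, and
$$B(\rho)=fP(\rho)^2. \tag{12}$$
Hence good points exist. For a simple $\rho$ the condition $B(\rho)\ne0$ is automatic, since $S(\rho)\neq0$.

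On the generalized eigenspace of an eigenvalue of multiplicity $k$, $S(\rho)$ is a nonzero multiple of $(L-\rho)^{k-1}$. It vanishes on the other generalized eigenspaces. So at a good point $\Pi v$ is a cyclic vector for $L|_E$. Every tangent vector $\xi$ thus has $\Pi\xi=Q(L)\Pi v$ for a unique real polynomial $Q$ of degree less than $\ell$. Since $S(z)Q(L)\equiv Q(z)S(z)\pmod\chi$,
$$g(Sv,\xi)\equiv QB,\qquad I_\xi\equiv Q^2B\pmod{\chi_1}. \tag{13}$$

**Lemma 7.** *Multiplicities are locally constant on the set of good points.*

*Proof.* Let the velocity of a curve of good points correspond to the polynomials $Q_s$. By (3) and (10),
$$\frac d{ds}\operatorname{tr}h(L)|_E=2g\big((h'Q_s)(L)\Pi\Lambda,v\big)=\operatorname{tr}(h'Q_sP)(L)|_E.$$
For $h=z,\dots,z^\ell$, Newton's identities make this a closed system of ODEs for the power sums of the moving eigenvalues. Moving each root by $\dot z=Q_s(z)P(z)$ gives a solution, which preserves multiplicities. By uniqueness it is the solution. ∎

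### 4.3. The equations of motion

Fix any good base point. Choose a holomorphic branch of $\omega$ on a domain $D$, the upper half-plane slit from a root of $P$ if one lies there. The slit is an upward ray missing the moving eigenvalues at the base point. Also choose a positive branch on $(r_0,r_1)$, if this interval exists.

For a moving eigenvalue $\rho$ of multiplicity $k$ with $\operatorname{Im}\rho\ge0$, choose a local square root of $B$ and expand
$$\frac{\omega\sqrt B}{P\chi}=\sum_{j=1}^k\frac{y_j}{(z-\rho)^j}+\text{holomorphic},\qquad y_k\ne0. \tag{14}$$

Consider a geodesic through good points with $I(\rho)\ne0$. By (13) we can choose $\sqrt I\equiv Q\sqrt B$ modulo $(z-\rho)^k$. Then $\omega b/(P\sqrt I)$ has the same principal part as (14). Write
$$\frac{\omega\sqrt I}{\chi}=\sum_{j=1}^k\frac{\eta_j}{(z-\rho)^j}+\text{holomorphic}.$$
Comparing principal parts in (11) gives
$$\dot y_1=0,\qquad\dot\rho=\frac{\eta_k}{y_k},\qquad\dot y_{j+1}=j(\eta_j-y_j\dot\rho)\quad(1\le j<k). \tag{15}$$
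The polynomial $I$ is constant, and the $\eta_j$ depend only on $\sqrt I$ and the eigenvalues. So (15), taken over all $\rho$, is a closed system.

For real $\rho$ put $\epsilon_\rho=\operatorname{sign}B(\rho)$. If $\epsilon_\rho=-1$, divide the $y_j$ and $\eta_j$ by $\sqrt{-1}$. They are then real in all cases, and (15) is unchanged.

Fix $\chi_0$ and all the data $k$, $y_1$, $\epsilon_\rho$ as at the base point. A *state* is a choice of $(\rho,y_2,\dots,y_k)$ for each moving eigenvalue with $\operatorname{Im}\rho\geq0$, such that:

- the nonreal $\rho$ are distinct points of $D$, with complex $y_j$ and $y_k\ne0$;
- the real $\rho$ are distinct points of $(r_0,r_1)$ in their original order, with real $y_j$ and with $y_k$ nonzero of its original sign.

The states form a connected $\ell$-manifold $\mathcal X$. A state is *attained* if it comes from a good point, for some choice of the roots $\sqrt B$.

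A real polynomial $I$ is *admissible* at a state if $I=\chi_0J$ with $\deg J<\ell$, $I(\rho)\ne0$ for all $\rho$, and $\epsilon_\rho I(\rho)>0$ for real $\rho$. With a choice of $\sqrt I$ at each $\rho$, it defines by (15) a smooth vector field near that state.

**Proposition 8.** *Every solution of (15) in $\mathcal X$, with $I$ admissible along it, is the curve of states of a segment of a geodesic $\gamma:\mathbb R\to M$.*

*Proof.* First suppose one state of the solution is attained, at a point $x$. By the Chinese remainder theorem there is a real $Q$ with $Q\sqrt B\equiv\sqrt I$ modulo $(z-\rho)^k$ for each $\rho$. Put $\xi=Q(L)\Pi v$. Then $I_\xi$ is divisible by $\chi_0$, congruent to $I$ modulo $\chi_1$, and of degree less than $n$. So $I_\xi=I$.

The geodesic of $\xi$ exists for all time. By uniqueness for (15), it realizes the solution as long as its points are good. At a limit time inside the interval of the solution, $\chi$ still has $\ell$ moving roots, and $B(\rho)\ne0$ by (14). So the limit point is good, and the geodesic realizes the whole solution.

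It remains to show that all states are attained. At any state, interpolation lets us prescribe the $\eta_j$ freely, subject to $\eta_k\ne0$ and to reality at real $\rho$. By (15), the velocity depends on the $\eta_j$ through a linear isomorphism. So near any state, $\ell$ admissible vector fields form a frame.

Their flows join that state to all nearby states, and preserve attainment in both time directions. Thus the attained states form a nonempty open and closed subset of $\mathcal X$. ∎

### 4.4. The contradiction

We use Proposition 8 as follows. Given a solution on $0<s\le s_0$, its geodesic continues through $s=0$. Symmetric polynomials in the eigenvalues of any cluster at $\gamma(0)$ must then be smooth at $s=0$. Each step below applies to every good base point.

**Step 1. No moving eigenvalue has multiplicity $k\ge3$.**

Write $y=y_k$, and let $w$ denote all the other state variables. System (15) has the form
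$$\dot w=F_0(w)+F_1(w)(y^{-1}),\qquad\dot y=G_0(w)+G_1(w)y^{-1},$$
with smooth coefficients, $F_1(w)$ real-linear, and $G_1=-(k-1)y_{k-1}\eta_k$.

Since $k\ge3$, $y_{k-1}$ is a free variable. Choose $w_0$ and an admissible $I$ so that $G_1(w_0)>0$. Substitute $s=\tau^2$ and $y=\tau Y$, and use the time $\sigma=\log\tau$:
$$\frac{d\tau}{d\sigma}=\tau,\qquad \frac{dw}{d\sigma}=2\tau^2F_0+2\tau F_1(Y^{-1}),\qquad \frac{dY}{d\sigma}=-Y+2\tau G_0+\frac{2G_1}Y.$$
There is an equilibrium at $\tau=0$, $w=w_0$, $Y=\pm\sqrt{2G_1(w_0)}$, where we take the sign required by $\mathcal X$. Its linearization has the simple eigenvalue $1$, and the eigenvalues $0$ and $-2$ on $\{\tau=0\}$.

The unstable curve is therefore transverse to $\{\tau=0\}$. It gives a solution on $0<s\le s_0$ with $w\to w_0$ and $y\to0$ as $s\to0$. Then $|\dot\rho|=|\eta_k/y|\to\infty$. But $\rho$ is the mean of a cluster at $\gamma(0)$, so it is smooth at $s=0$. This is a contradiction.

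**Step 2. No moving eigenvalue has multiplicity $2$.**

Let $\rho$ be one, with generalized eigenspace $E_\rho$, and put $\kappa=\chi''(\rho)/2\ne0$. For $X\in E_\rho$, Lemma 1 gives
$$\kappa NX=S(\rho)X=fX(\rho)V,\qquad X(\lambda)=X(\rho). \tag{16}$$
So (4) gives $\nabla_VV=0$ and $V(f)=2\kappa$.

All eigenvalues are constant in the direction $V$. Let $\tilde\rho$ be another multiple moving eigenvalue, with associated $\tilde V$ and $\tilde f$. Applying (4) to it with $X=V/(\rho-\tilde\rho)$ gives $\nabla_V\tilde V=0$ and $V(\tilde f)=0$.

Let $c$ be the value of $-f/2\kappa$ at the base point. Put $W=cV$ if $\rho$ is real, and $W=cV+\bar c\bar V$ otherwise. The integral curve of $W$ is a geodesic. Along it the spectrum is constant, $f=(1-s)f(0)$, and $\tilde f$ is constant for $\tilde\rho\ne\rho,\bar\rho$. By (12) and completeness, the geodesic stays good, and these statements hold, for $0\le s<1$.

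At $s=1$, (16) shows that $L=\rho$ on $E_\rho$. The vector $V$ is the $E_\rho$-component of $\Lambda$, so it has a limit. This limit is null, and it is nonzero because $g(V,v)=P(\rho)$.

The nondegenerate plane $E_\rho$ therefore contains a null vector $X$ with $X(\lambda)=g(X,V)=1$, which is real if $\rho$ is. Lemma 3 now contradicts (B).

So all moving eigenvalues at good points are simple, and (15) reduces to
$$\dot\rho=\text{const}\cdot\frac{\omega(\rho)\sqrt{I(\rho)}}{\chi'(\rho)}, \tag{17}$$
with a nonzero constant for each $\rho$.

**Step 3. The moving eigenvalues at good points are real.**

Suppose $\rho$ is not. Take a large real $t$, which by (B) is nowhere an eigenvalue. The branch $\omega$ extends from $D$ across $t$.

Place $\rho$ at $t$ and keep the other eigenvalues where they are. Choose $I=\chi_0J$ admissible at the others, with $I(t)=\pm1$. Since $\chi'(\rho)$ is $\rho-\bar\rho$ times a nonvanishing factor, the time change $ds=\operatorname{Im}\rho\,d\tau$ makes (17) smooth near this configuration.

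At the configuration, $d\rho/d\tau$ is a fixed nonzero multiple of $\sqrt{I(t)}$. We may choose $\sqrt{I(t)}$ to be any fourth root of unity, so we can arrange $\operatorname{Im}(d\rho/d\tau)>0$. This gives a solution in $\mathcal X$ with $\rho\to t$ as $s\to0^+$. Then $t$ is an eigenvalue at $\gamma(0)$, a contradiction.

**Step 4. $\ell=1$.**

Otherwise let $\rho_1<\rho_2$ be the two smallest moving eigenvalues, with signs $\epsilon_1,\epsilon_2$. Place both at a point $t\in(r_0,r_1)$ below the others. With $ds=(\rho_2-\rho_1)\,d\tau$, equation (17) becomes
$$d\rho_i/d\tau=h_i\sqrt{\epsilon_iI(\rho_i)}\qquad(i=1,2).$$
The $h_i$ are smooth and nonvanishing, and we may choose their signs. The remaining equations are smooth. Choose $I$ admissible at the other eigenvalues, and at $t$ as follows.

- If $\epsilon_1=\epsilon_2$, take $\epsilon_1I(t)>0$ and $h_1<0<h_2$. The solution starting at the collision has $\rho_2-\rho_1\asymp\tau\asymp s^{1/2}$.
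- If $\epsilon_1=-\epsilon_2$, take $I(t)=0$ and $\epsilon_2I'(t)>0$. Put $\rho_1=t-a_1^2$ and $\rho_2=t+a_2^2$. The system becomes smooth, with $da_i/d\tau>0$ for suitable signs. The solution starting at $a_1=a_2=0$ has $\rho_2-\rho_1\asymp\tau^2\asymp s^{2/3}$.

In both cases we prescribed at most $\ell$ interpolation data for $J$, so such an $I$ exists.

The discriminant $(\rho_2-\rho_1)^2$ of this cluster is smooth along $\gamma$ near $s=0$. It is nonnegative on both sides, since a point where it is negative would be good and would contradict Step 3. It is therefore $O(s^2)$, which contradicts both rates.

**Step 5. The metric is definite.**

Since $\ell=1$, we have $r_0<r_1$, and all eigenvalues on $M$ lie in $[r_0,r_1]$. By partial fractions, $\omega^2$ is a constant times $|z-r_0|^{e_0}|z-r_1|^{e_1}$ with $e_0+e_1=n+1$. Also $I=c\chi_0$ with $c\neq0$ constant, $\chi'(\rho)=\chi_0(\rho)$, and $\deg\chi_0=n-1$. So (17) gives
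$$\dot\rho^2=C(\rho-r_0)^\alpha(r_1-\rho)^\beta,\qquad\alpha+\beta=2,\quad C>0.$$
By Proposition 8, a geodesic realizes a solution running through all of $(r_0,r_1)$.

By symmetry assume $\alpha\le1$. Then $\rho$ reaches $r_0$ at a finite time $s_0$, with $\rho-r_0\asymp|s-s_0|^{2/(2-\alpha)}$. The sum of the cluster at $r_0$ is smooth and has a minimum at $\gamma(s_0)$. Hence $\rho-r_0=O((s-s_0)^2)$, which forces $\alpha=\beta=1$. So both endpoints are reached in finite time.

For a simple eigenvalue, $I(\rho)=\chi'(\rho)\dot\rho^2/g(V,V)$. Thus $g(V,V)=\dot\rho^2/c$. Renormalize $L$ so that $r_0=0$ and $r_1=1$. Then the open segment consists of elementary points, and $u$ is constant along it.

The signatures of $E_0$ and $E_1$ are constant along the segment. Lemma 2, applied at both ends, shows that $ug$ is positive definite. This contradiction proves Theorem B whenever $\dim\mathcal S_0=2$, in particular for $n\ge3$. ∎

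## 5. Complete Lorentzian surfaces

It remains to show that $\dim\mathcal S_0=2$ when $n=2$. We need a Liouville theorem.

**Lemma 9.** *Let $\Omega$ be a connected surface with a commuting frame $\partial_x,\partial_y$, and let $h>0$ satisfy $h_{xx}+h_{yy}=0$. Suppose $\int h=\infty$ along every forward trajectory of $\pm\partial_x,\pm\partial_y$ with finite lifetime. Then $h$ is constant.*

*Proof.* Fix a point. Say that a rectangle with corner $0$ *develops* if the local $\mathbb R^2$-action based at this point is defined on it.

(i) *If $[0,a)\times[0,b)$ and $\{0\}\times[0,b]$ develop, so does $[0,a)\times[0,b]$.* Otherwise the horizontal trajectory at height $b$ has lifetime $T<a'<a$ for some $a'$. Put $\varphi=\sin^2(\pi x/a')$ and $m(y)=\int_0^{a'}\varphi h\,dx>0$. Since $\varphi''\ge-C\varphi$,
$$m''=-\int_0^{a'}\varphi''h\,dx\le Cm.$$
So $m$ is bounded as $y\to b$. By Fatou's lemma, $h$ is integrable along that trajectory, a contradiction.

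(ii) *If the bottom and left sides of a closed rectangle develop, so does the rectangle.* Suppose not, and enlarge the rectangle slightly. Let $\mathcal W$ be the set of its points $(x,y)$ for which $[0,x]\times[0,y]$ develops. This set is relatively open and stable under decreasing $x$ or $y$. Its boundary therefore contains an interior arc that is a Lipschitz graph over the antidiagonal.

Let $p$ lie on this arc. By (i) and its mirror image, the rectangle with corners $0$ and $p$ lies in $\mathcal W$ except for $p$. So the horizontal and the vertical trajectory both end at $p$, and $h$ is unbounded on both. Where the arc has a tangent, one of the two is nontangential. This contradicts (Q5).

By (ii), horizontal lifetimes are constant along vertical trajectories. A finite lifetime would again contradict (Q5), now on a straight edge. The same holds with $x$ and $y$ exchanged, so both fields are complete. Then $h$ lifts to a positive harmonic function on $\mathbb R^2$ and is constant. ∎

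For $C\in\mathcal S$ and a null frame with $g(X,Y)=1$, put
$$p=g(CX,X),\qquad q=g(CY,Y),\qquad\lambda_C=\tfrac12\operatorname{tr}C.$$
Then $\det C=\lambda_C^2-pq$, and $X$ is an eigenvector exactly when $p=0$. In a parallel frame along the geodesic of $X$, (1) gives
$$\dot p=0,\qquad\dot q=2Y(\lambda_C). \tag{18}$$
In null coordinates with $g=2w\,dx\,dy$, (1) gives $g(C\partial_x,\partial_x)=\alpha(y)w^2$ and $g(C\partial_y,\partial_y)=\beta(x)w^2$, where
$$\partial_x\lambda_C=\alpha w_y+\tfrac12\alpha'w,\qquad\partial_y\lambda_C=\beta w_x+\tfrac12\beta'w. \tag{19}$$

**Claim 1. The eigenvalues of $L$ are real everywhere.**

Otherwise, for some small $t\ne0$, the invertible tensor $C=A_t$ has nonconstant trace and has nonreal eigenvalues $\lambda_C\pm ih$ somewhere. Let $\Omega$ be a component of the set where $h>0$.

On $\Omega$ we can normalize null coordinates so that $\alpha=1$ and $\beta=-1$. They are unique up to translations and signs, so they give a commuting frame on the universal cover. In these coordinates $h=|w|$, which is harmonic by (19). The affine parameter on coordinate lines is $\int h$.

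Suppose a coordinate line has finite lifetime and $\int h<\infty$. By completeness it reaches, at a finite parameter $s_0$, a point of $\partial\Omega$. There $h^2=-pq$ vanishes. Since $p$ is a nonzero constant, $q(s_0)=0$, so $Y$ is a null eigenvector.

As $C$ is everywhere invertible, Lemma 3(a) gives $Y(\lambda_C)=0$. By (18), $h=O(|s-s_0|)$. So the lifetime $\int ds/h$ is infinite, a contradiction.

By Lemma 9, $h$ is constant on $\Omega$. Then $\Omega=M$, and $\lambda_C$ is constant by (19). This contradicts the choice of $C$.

**Claim 2. If $C\in\mathcal S_0$, $X$ is null and $g(CX,X)=0$, then $X(\lambda_C)=0$.**

The curve $A_t$ is analytic in $t$, so its values on any interval span $\mathcal S_0$. Put $p_t=g(A_tX,X)$. If $p_t\equiv0$, apply Lemma 3(a) to each invertible $A_t$.

Otherwise, on an interval where $p_t\ne0$, put $C_t=A_t/p_t$. Along the geodesic of $X$, put $\lambda_t=\lambda_{C_t}$ and $\Delta_t=\det C_t>0$. The tensor $\partial_tC_t$ has $p=0$. So its determinant is $(\partial_t\lambda_t)^2$, and $\partial_t\lambda_t$ is affine in $s$ by Lemma 3(a).

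Since $(\partial_tA_t)A_t^{-1}=\phi_t^*L$, Claim 1 shows that $(\partial_tC_t)C_t^{-1}$ has real eigenvalues. Its trace is $\partial_t\Delta_t/\Delta_t$ and its determinant is $(\partial_t\lambda_t)^2/\Delta_t$. Therefore
$$|\partial_t\sqrt{\Delta_t}|\ge|\partial_t\lambda_t|.$$

Suppose the slope in $s$ of $\partial_t\lambda_t$ is nonzero for some $t$. Then on some region $[t_0,t_1]\times[s_0,\infty)$, the function $\partial_t\sqrt{\Delta_t}$ has constant sign and modulus at least $cs$, with $c>0$. For $t=t_0$ or $t=t_1$ this gives $\Delta_t\ge c's^2$ for all $s\geq s_0$, with $c'>0$. Then $\int^\infty ds/\det A_t<\infty$, contradicting completeness of $g_{A_t}$.

So $X(\lambda_t)$ is independent of $t$. On $\mathcal S_0$, the functional $X(\lambda_C)$ is thus a multiple of $g(CX,X)$, which proves the claim.

**Claim 3. $\dim\mathcal S_0=2$.**

Take null coordinates on a rectangle where $d\operatorname{tr}L\ne0$. By Claim 2 and (19), for every $C\in\mathcal S_0$, $\alpha'$ vanishes at each zero of $\alpha$. Hence, where one of the functions $\alpha$ is nonzero, all the others are constant multiples of it. The same holds for $\beta$. After shrinking and reparametrizing, all the $\alpha$ and $\beta$ are constants.

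The map $C\mapsto(\alpha,\beta)$ has kernel $\mathbb R\,\mathrm{Id}$. If $\dim\mathcal S_0\ge3$, it is onto $\mathbb R^2$. Exchanging $x$ and $y$ if necessary, we then find $C\in\mathcal S_0$ with $\alpha=0$ and with $\lambda_C$ nonconstant on the rectangle.

The complete null geodesics extending the lines $y=\text{const}$ sweep out an open set. Along them $p=0$, so $X(\lambda_C)=0$ by Claim 2. Thus $\operatorname{grad}\lambda_C=Y(\lambda_C)X$ is a null gradient on this open set, hence a geodesic vector field.

It follows that $Y(\lambda_C)$ is a nonzero constant along one of these geodesics. By (18), $q$ has a zero on it. At that point $g(CY,Y)=0$ and $Y(\lambda_C)\ne0$, contradicting Claim 2.

This proves Claim 3 and completes the proof of Theorem B. ∎
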